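\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Einstein relation in correlated media]{The Einstein relation for diffusions in correlated media and its failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Einstein relation between mobility and diffusivity can fail for a reversible diffusion in a smooth, uniformly elliptic, stationary and mixing medium, in every dimension $d\ge 2$. We also find how much independence restores it. Suppose that the medium can be read off from independent noise within distance $r$, except with probability $r^{-\kappa}$. If $\kappa>d-1$, the relation holds for all limit points of the empirical velocity. For $\kappa<d-1$ there are media with diffusivity close to the identity in which the velocity is exactly linear in the force, with any prescribed positive slope. The positive result also covers Gaussian media with logarithmically decaying correlations.
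\end{abstract}

\maketitle

\section{Introduction}

Consider a particle diffusing in a disordered medium at equilibrium. On large scales it resembles a Brownian motion, whose covariance matrix $\Sigma$ is called the \textit{diffusivity}. Now push the particle with a constant force of strength $\lambda>0$ in the direction of a unit vector $e$, so that it acquires a long-run velocity $\ell(\lambda)$. The \textit{Einstein relation} \cite{E} predicts that
\begin{equation}\label{einstein}
\lim_{\lambda\downarrow 0}\frac{\ell(\lambda)}{\lambda}=\Sigma e .
\end{equation}
The left side is called the \textit{mobility}. It is hard to compute because time goes to infinity before the force goes to zero, and by then the medium seen from the particle is no longer in equilibrium.

In what follows $d\ge2$ and $\Lambda\ge1$. A \textit{medium} is a pair $\omega=(a,m)$ of measurable functions on $\rr^d$, where $a$ is a symmetric matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$ and $m$ is a number in the same interval. The particle is the diffusion $X$, started at the origin, with generator
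\begin{equation}\label{generator}
\gen=\frac{1}{2m}\dv(a\nabla)+\frac{\lambda}{m}\,ae\cdot\nabla
=\frac{e^{-2\lambda e\cdot x}}{2m}\dv\left(e^{2\lambda e\cdot x}a\nabla\right).
\end{equation}
The choice $a=mI$ gives Brownian motion in a bounded potential. We write $P_x,E_x$ for the diffusion started at $x$ in a fixed medium, and $\PP,\EE$ when the medium is averaged as well.

The diffusivity exists as soon as the medium is stationary and ergodic \cite{JKO,O}. The theorem of Lebowitz and Rost \cite{LR}, which gives the predicted displacement at times of order $\lambda^{-2}$, needs no mixing either. The relation \eqref{einstein} itself was proved by Gantert, Mathieu, and Piatnitski \cite{GMP} for smooth media with a finite range of dependence. To our knowledge it has been open whether ergodicity suffices for \eqref{einstein} and, if not, how much independence is needed.

We answer both questions. Suppose that the medium is a translation equivariant function of independent noise. Suppose also that, outside an event of probability $O(r^{-\kappa})$, its restriction to a unit cube agrees with a function of the noise within distance $r$. The critical value of $\kappa$ is $d-1$. For $\kappa>d-1$ we prove that
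\begin{equation}\label{mainlimit}
\lim_{\lambda\downarrow0}\;\EE\left[\limsup_{t\to\infty}\abs{\frac{X(t)}{\lambda t}-\Sigma e}\right]=0 ,
\end{equation}
and for $\kappa<d-1$ we disprove \eqref{einstein}. The value $d-1$ has a geometric reason: $r^{1-d}$ is the smallest order of density at which a set of unit cubes can contain a path across every box of side $r$. In the positive result the agreement need only be approximate, and the error may decay extremely slowly.

Two limitations should be stated. First, \eqref{mainlimit} controls every limit point of $X(t)/t$, and so gives \eqref{einstein} whenever $\ell(\lambda)$ exists, but we do not prove a law of large numbers at fixed $\lambda$ in this generality. In our counterexample $\ell(\lambda)$ does exist. Second, we do not decide the borderline case $\kappa=d-1$.

Our positive result uses no regeneration times. At scale $1/\lambda$ most of the medium is close to its homogenized limit. We bound the time spent in the remainder simultaneously over all paths that advance at a steady rate, in the manner of greedy lattice animals \cite{CGGK}. The dependence between the particle and the medium then plays no role.

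We mention some other related work. Mathieu and Piatnitski \cite{MP} study steady states and their linear response for the model of \cite{GMP}. For independent random conductances, see Komorowski and Olla \cite{KO} and Gantert, Guo, and Nagel \cite{GGN}. Guo \cite{G} treats balanced independent environments, and Ben Arous, Hu, Olla, and Zeitouni \cite{BHOZ} treat Galton--Watson trees. For reversible walks on the line, Lam and Depauw \cite{LD} need no mixing. The idea of guiding a walk along a stationary directed forest comes from counterexamples to the zero-one law for non-reversible walks, due to Zerner and Merkl \cite{ZM} and to Bramson, Zeitouni, and Zerner \cite{BZZ}. The latter paper uses widening channels, and the exponent $d-1$ appears there as the best tail exponent for the depth of a forest. In our problem the drift cannot be prescribed. We may only choose a symmetric matrix field, and the same field has to work for arbitrarily weak forces.

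Section \ref{sec:prelim} collects the analytic facts we need. In Section \ref{sec:positive} we prove \eqref{mainlimit}, as Theorem \ref{thm:positive}, and apply it to Gaussian, Boolean, and finitary media. Section \ref{sec:example} constructs the counterexample. It is a sparse network of merging channels, which is almost invisible at equilibrium but captures the particle forever once a force is applied. The outcome is the following.

\begin{thm}\label{thm:example}
Let $d\ge2$, $\mu>0$, and $\epsilon>0$, and let $e$ be the first coordinate vector. There is a medium with $m=1$ and the following properties.
\begin{enumerate}
\item[(i)] It is an $\rr^d$-equivariant function of Poisson processes, hence stationary and mixing. It is uniformly elliptic, and each derivative of $a$ has a deterministic bound.
\item[(ii)] For $r\ge3$, outside an event of probability $Cr^{1-d}(\log r)^{C}$, it agrees on the unit cube with a function of the Poisson processes within distance $r$.
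\item[(iii)] Its diffusivity satisfies $\abs{\Sigma-I}<\epsilon$.
\item[(iv)] In almost every realization of the medium, for every $\lambda>0$,
\[
\lim_{t\to\infty}\frac{X(t)}{t}=\mu\lambda e\qquad\text{almost surely}.
\]
\end{enumerate}
In particular, \eqref{einstein} fails if $\epsilon<\abs{\mu-1}$.
\end{thm}

\section{Preliminaries}\label{sec:prelim}

\subsection{Heat kernel bounds and homogenization}

The process $Y(t)=\lambda X(t/\lambda^2)$ is the diffusion with force of strength one in the medium $\omega_\lambda=\omega(\cdot/\lambda)$, which has the same $\Lambda$. Estimates that hold in every medium therefore need only be stated for $Y$. In this section the positive constants $c,C,\alpha$ depend only on $d$ and $\Lambda$.

The following facts are classical. For (i), see Aronson \cite{A} and Stroock \cite{S}. Part (ii) combines the De Giorgi--Nash estimate \cite[Chap.~8]{GT} with that of Meyers \cite{M}. A general $m$ is obtained from $m=1$ by a time change whose rate lies in $[\Lambda^{-1},\Lambda]$.

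\begin{thm}\label{thm:classical}
Let $Y$ have generator \eqref{generator} with $\lambda=1$, in an arbitrary medium.
\begin{enumerate}
\item[(i)] $Y$ is a continuous strong Markov process. If $m=1$ and $0<t\le1$, its transition density satisfies
\[
c\,t^{-d/2}e^{-C\abs{x-y}^2/t}\le p_t(x,y)\le C\,t^{-d/2}e^{-c\abs{x-y}^2/t},
\]
and $P_x(\sup_{s\le t}\abs{Y(s)-x}\ge\rho)\le Ce^{-c\rho^2/t}$ for all $\rho>0$.
\item[(ii)] Let $\tau$ be the exit time from a ball $B$ of radius $2d$. Let $g$ be affine with $\abs{\nabla g}\le1$, and let $\abs{s}\le\Lambda^2$. Then $u(x)=E_x[g(Y(\tau))-s\tau]$ is the weak solution of
\begin{equation}\label{dirichlet}
\dv\left(e^{2e\cdot x}a\nabla u\right)=2s\,m\,e^{2e\cdot x}\ \text{ in } B,\qquad u=g\ \text{ on }\partial B .
\end{equation}
The norms of $u-g$ in $C^{\alpha}(\overline B)$ and in $W^{1,2+\alpha}(B)$ are at most $C$.
\end{enumerate}
\end{thm}

We use stochastic homogenization only in its qualitative form; see Jikov, Kozlov, and Oleinik \cite{JKO}. The weight $\phi$ below is permitted because homogenization is local.

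\begin{thm}\label{thm:homog}
Let $\omega$ be stationary and ergodic under $\zz^d$, and let $\langle\cdot\rangle$ denote the expectation of the average over the unit cube. There is a constant symmetric matrix $\bar a$, with
\begin{equation}\label{voigt}
\langle a^{-1}\rangle^{-1}\le\bar a\le\langle a\rangle ,
\end{equation}
for which the following holds almost surely. Let $\phi$ be smooth and positive on a closed ball, and let $f_\lambda\to f$ weakly in $\mathbf L^2$ as $\lambda\downarrow0$. Then the solutions of $\dv(\phi\,a(\cdot/\lambda)\nabla u_\lambda)=f_\lambda$ with fixed affine boundary values converge weakly in $H^1$ to the solution of $\dv(\phi\,\bar a\nabla u)=f$ with those boundary values.
\end{thm}

The diffusivity is given by $\Sigma=\bar a/\langle m\rangle$.

We also need to know that the particle advances at a positive rate in every medium. Estimates of this kind, with a spectral proof, appear in \cite{GMP}. We include the short argument.

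\begin{lemma}\label{lem:ballistic}
In every medium, for all $x\in\rr^d$ and $T>0$,
\[
P_x\left(e\cdot(Y(t)-x)<ct\ \text{ for some } t\ge T\right)\le Ce^{-cT}.
\]
\end{lemma}

\begin{proof}
By a translation and a time change we may take $x=0$ and $m=1$. The process is then symmetric with respect to $\nu(dy)=e^{2e\cdot y}dy$. For a test function $f=e^{-e\cdot y}g$,
\[
\int\abs{e\cdot\nabla f}^2d\nu=\int(e\cdot\nabla g-g)^2dy\ge\int g^2dy=\int f^2d\nu .
\]
Hence the semigroup has norm at most $e^{-\gamma t}$ on $\mathbf L^2(\nu)$, where $\gamma=1/(2\Lambda)$. Let $A_n=\{y:\ e\cdot y\le\gamma n/2,\ \abs y\le n^2\}$. The Markov property at time one and the Cauchy--Schwarz inequality give
\[
P_0(Y(n)\in A_n)\le\left(\int p_1(0,y)^2e^{-2e\cdot y}dy\right)^{1/2}e^{-\gamma(n-1)}\nu(A_n)^{1/2}\le Cn^de^{-\gamma n/2}.
\]
Except with probability $Cne^{-cn^2}$, the process moves by at most $\gamma n/4$ during each of the intervals $[i,i+1]$, $0\le i\le n$. If this happens and $Y(n)\notin A_n$, then $e\cdot Y(t)\ge\gamma n/4$ on $[n,n+1]$. Now sum over $n\ge\lfloor T\rfloor$.
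\end{proof}

\section{The Einstein relation under weak dependence}\label{sec:positive}

Let $\xi=(\xi_z,\ z\in\zz^d)$ be independent and identically distributed, with values in any measurable space. A \textit{factor} is a medium that is a measurable function of $\xi$ commuting with the shifts of $\zz^d$. It is stationary and ergodic. A factor has \textit{radius} $r$ if its restriction to $[0,1)^d$ depends only on the $\xi_z$ with $\abs z_\infty\le r$.

\begin{defn}\label{def:approx}
A factor $\omega$ is \textit{approximable with exponent} $\kappa$ if for each $r\ge3$ there is a factor $\omega^r$ of radius $r$ such that
\[
\PP\left(\int_{[0,1)^d}\abs{\omega-\omega^r}\,dx>\delta(r)\right)\le Cr^{-\kappa},
\]
where $\delta\ge0$ is nonincreasing and $\int_3^\infty\delta(r)\,(r\log r)^{-1}dr<\infty$.
\end{defn}

\begin{thm}\label{thm:positive}
If $\omega$ is approximable with some exponent $\kappa>d-1$, then \eqref{mainlimit} holds for every unit vector $e$.
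\end{thm}

The medium of Theorem \ref{thm:example} is approximable with every exponent $\kappa<d-1$, and with $\delta=0$. Thus $d-1$ cannot be lowered.

\subsection{Averages along thin paths}

A \textit{path} is a sequence $z_0=0,z_1,\ldots,z_{n-1}$ in $\zz^d$ with $\abs{z_{j+1}-z_j}\le4d$. A set of indices $J\subseteq\{0,\ldots,n-1\}$ is \textit{$M$-thin} for this path if every cube of side $s\ge1$ contains $z_j$ for at most $Ms$ indices $j\in J$. For $G:\zz^d\to[0,\infty)$, put
\[
G^*_M=\sup\ \frac1n\sum_{j\in J}G(z_j),
\]
the supremum being over all $n$, all paths, and all $M$-thin $J$. A random field is \textit{$r$-dependent} if its restrictions to two sets at $\ell^\infty$-distance greater than $r$ are independent.

\begin{lemma}\label{lem:thin}
Let $r\ge4d$ be an integer and let $0<\theta\le1/2$. Let $G$ be an $r$-dependent field with values in $[0,1]$ such that $\EE G(z)\le\theta r^{1-d}$ for all $z$. Then
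\[
\EE G^*_M\le\frac{CM}{\log(1/\theta)},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
A thin set of indices uses each site at most $M$ times. Thus the supremum over $n<r$ is at most
\[
2M\sum_{s}\frac1s\sum_{\abs z\le4ds}G(z),
\]
where $s$ runs over the powers of two in $[1,2r]$. As $d\ge2$, this has expectation at most $CM\theta$.

For $n\ge r$, tile $\zz^d$ by cubes of side $r$. Call a tile \textit{heavy} if the sum of $G$ over it exceeds $r\sqrt\theta$. By Markov's inequality this has probability at most $\sqrt\theta$. Two tiles are adjacent if their indices are at $\ell^\infty$-distance one. Let $Z$ be the supremum of the proportion of heavy tiles, over finite connected sets of tiles containing the tile of the origin.

A path with $n$ points meets at most $Cn/r$ tiles, and they form such a set. A heavy tile contributes at most $Mr$ to $\sum_JG(z_j)$, by thinness at scale $r$. Any other tile contributes at most $Mr\sqrt\theta$, by thinness at scale one. So the supremum over $n\ge r$ is at most $CM(\sqrt\theta+Z)$.

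There are at most $C^N$ ways to choose a connected set of $N$ tiles as above together with a subset of it. Among any $hN$ tiles, at least $2^{-d}hN$ have the same index modulo two, and these tiles are independent. Therefore
\[
\PP(Z>h)\le\min\Big\{1,\ \sum_{N\ge1}\big(C\theta^{h/2^{d+1}}\big)^N\Big\}\le2C\theta^{h/2^{d+1}}.
\]
Integrating over $h>0$ gives $\EE Z\le C/\log(1/\theta)$.
\end{proof}

\subsection{Coarse graining of the diffusion}

Fix $v=\Sigma e$. For any medium $\omega'$ and any ball $B$ of radius $2d$, define the \textit{defect}
\[
D(\omega',B)=\sup_{x\in B}\abs{E_x\left[Y(\tau)-x-\tau v\right]},
\]
where $Y$ runs in $\omega'$ with force of strength one and $\tau$ is its exit time from $B$. The defect depends only on the restriction of $\omega'$ to $B$. It does not change if both are translated together, and it is at most $C$ by Theorem \ref{thm:classical}.

\begin{lemma}\label{lem:defect}
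There is $\beta=\beta(d,\Lambda)\in(0,1)$ such that, for any two media,
\begin{equation}\label{defectcont}
\abs{D(\omega',B)-D(\omega'',B)}\le C\norm{\omega'-\omega''}_{\mathbf L^1(B)}^\beta .
\end{equation}
Moreover, $D(\omega_\lambda,B)\to0$ almost surely as $\lambda\downarrow0$, for each fixed $B$.
\end{lemma}

\begin{proof}
Let $u',u''$ solve \eqref{dirichlet} in the two media, with $g(x)=x_i$ and $s=v_i$. Testing the difference of the equations against $u'-u''$ gives
\[
\norm{u'-u''}_{H^1}\le C\norm{(a'-a'')\nabla u'}_{2}+C\norm{m'-m''}_2 .
\]
By H\"older's inequality and the $W^{1,2+\alpha}$ bound, the right side is at most a constant times a positive power of $\norm{\omega'-\omega''}_1$. The $C^\alpha$ bound turns this into an estimate of the same kind for $\sup\abs{u'-u''}$. This proves \eqref{defectcont}.

In the medium $\omega_\lambda$, the ergodic theorem gives $m(\cdot/\lambda)\to\langle m\rangle$ weakly. Since $\bar ae=\langle m\rangle v$,
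\[
\dv\left(e^{2e\cdot x}\bar a\nabla x_i\right)=2v_i\langle m\rangle e^{2e\cdot x}.
\]
So the solutions of \eqref{dirichlet} converge weakly to $x_i$, by Theorem \ref{thm:homog}. They are equicontinuous, hence the convergence is uniform.
\end{proof}

Let $\lambda\le1/3$. For $z\in\zz^d$, let $B_z$ be the ball of radius $2d$ centered at $\lambda\lfloor z/\lambda\rfloor$, the integer part being taken in each coordinate. With these centers the variables $D(\omega_\lambda,B_z)$ are identically distributed. Run $Y$ in $\omega_\lambda$ from the origin and put $\tau_0=0$. Let $z_j$ be a lattice point nearest to $Y(\tau_j)$, and let $\tau_{j+1}$ be the first exit time from $B_{z_j}$ after $\tau_j$. The $z_j$ form a path. Write $\mathcal F_j$ for the history up to time $\tau_j$.

\begin{lemma}\label{lem:chain}
There are $c,C>0$, depending only on $d$ and $\Lambda$, such that the following hold in every realization of the medium.
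\begin{enumerate}
\item[(i)] Almost surely,
\[
\limsup_{t\to\infty}\abs{\frac{Y(t)}t-v}\le C\limsup_{n\to\infty}\frac1n\sum_{j<n}D(\omega_\lambda,B_{z_j}).
\]
\item[(ii)] For each $N\ge1$ there is a random set $J$ of indices, all of whose initial segments are $CN$-thin, such that
\[
E_0\sup_n\frac1n\,\#\{j<n:\ j\notin J\}\le Ce^{-cN}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The point $Y(\tau_j)$ lies in $B_{z_j}$, at distance at least one from its boundary. By Theorem \ref{thm:classical}(i), given $\mathcal F_j$, we have $\tau_{j+1}-\tau_j\ge c$ with probability at least $1/2$. Hence
\begin{equation}\label{slowclock}
P_0\left(\tau_{j+l}-\tau_j<cl\mid\mathcal F_j\right)\le e^{-cl},\qquad l\ge1,
\end{equation}
and in particular $\liminf\tau_n/n\ge c$. By Theorem \ref{thm:classical}(ii), the mean exit time from $B_z$ is bounded uniformly in the starting point. So is its second moment, by the Markov property. It follows that $\tau_{n+1}-\tau_n=o(n)$.

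The increments of $Y(\tau_j)-\tau_jv$ have bounded second moments, and their conditional means have length at most $D(\omega_\lambda,B_{z_j})$. The strong law for martingales now gives (i).

By \eqref{slowclock} and Lemma \ref{lem:ballistic}, there is $c_0>0$ for which the indicators
\[
I_{j,l}=1\left\{e\cdot(z_{j+l}-z_j)<c_0l\right\}
\]
satisfy $E_0(I_{j,l}\mid\mathcal F_j)\le Ce^{-cl}$. Let $J$ be the set of $j$ such that $I_{j,l}=0$ for all $l\ge N$. If $j\in J$ and $z_j,z_{j+l}$ lie in one cube of side $s$, then $l\le\max(N,s\sqrt d/c_0)$. This proves thinness.

Fix $l$. Along each residue class of $j$ modulo $l$, the variables $d_j=I_{j,l}-E_0(I_{j,l}\mid\mathcal F_j)$ are martingale differences with variance at most $Ce^{-cl}$. Summation by parts gives, for sums over one class,
\[
\sup_n\frac1n\Big\lvert\sum_{j<n}d_j\Big\rvert\le2\sup_n\Big\lvert\sum_{j<n}\frac{d_j}{j+1}\Big\rvert .
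\]
By Doob's inequality the right side has mean at most $Ce^{-cl/2}$. Adding the classes and the conditional means, we get $E_0\sup_nn^{-1}\sum_{j<n}I_{j,l}\le Cle^{-cl/2}$. Summing over $l\ge N$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Constants may now also depend on those in Definition \ref{def:approx}. Choose $b>1$ with $b(d-1)<\kappa$, and put $r_k=\lambda^{-b^k}$ for $k\ge0$. Fix $N$, and let $M=CN$ be the thinness constant in Lemma \ref{lem:chain}. Define
\[
D_0(z)=D\left(\omega^{r_0}_\lambda,B_z\right),\qquad F(z)=\norm{\omega_\lambda-\omega^{r_0}_\lambda}_{\mathbf L^1(B_z)} .
\]
Lemma \ref{lem:chain}, \eqref{defectcont}, and Jensen's inequality give
\begin{equation}\label{threeterms}
\EE\limsup_{t\to\infty}\abs{\frac{Y(t)}t-v}\le Ce^{-cN}+C\,\EE(D_0)^*_M+C\left(\EE F^*_M\right)^\beta .
\end{equation}
The left side is the expectation in \eqref{mainlimit}. Since $N$ is arbitrary, it is enough to show that the last two terms vanish as $\lambda\downarrow0$.

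Because $\lambda r_0=1$, the bounded field $D_0$ is $r$-dependent with $r$ depending only on $d$. Its mean does not depend on $z$. This mean tends to zero by Lemma \ref{lem:defect} and bounded convergence, since $\EE F(0)\le C(\delta(r_0)+r_0^{-\kappa})$. Lemma \ref{lem:thin} then shows that $\EE(D_0)^*_M\to0$.

For the last term, let $G_k(z)$ be the proportion, among the lattice unit cubes meeting $\lambda^{-1}B_z$, of those on which
\[
\int\abs{\omega^{r_{k+1}}-\omega^{r_k}}dx>2\delta(r_k).
\]
By the Borel--Cantelli lemma, $\omega^{r_k}\to\omega$ locally in $\mathbf L^1$. Telescoping therefore gives
\[
F(z)\le C\sum_{k\ge0}\left(\delta(r_k)+G_k(z)\right).
\]
The field $G_k$ is $Cr_{k+1}$-dependent and has mean at most $Cr_k^{-\kappa}$. For small $\lambda$, Lemma \ref{lem:thin} applies to it with $\theta=Cr_k^{b(d-1)-\kappa}$, and yields $\EE(G_k)^*_M\le CM/\log r_k$. Moreover, $\log r_k=b^k\log(1/\lambda)$, and the integral of $1/(r\log r)$ over $[r_{k-1},r_k]$ equals $\log b$. Consequently
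\[
\EE F^*_M\le C\delta(1/\lambda)+C\int_{1/\lambda}^\infty\frac{\delta(r)}{r\log r}\,dr+\frac{CM}{\log(1/\lambda)},
\]
which tends to zero.
\end{proof}

\subsection{Classes of approximable media}

The hypothesis is easy to check in the usual models with unbounded range of dependence.

\begin{cor}
The limit \eqref{mainlimit} holds for each of the following media.
\begin{enumerate}
\item[(i)] \textup{(Gaussian media.)} Here $\omega(x)=\Psi(g(x))$, with $\Psi$ Lipschitz and $g=q*W$. The white noise $W$ may be vector valued, and the kernel $q\in\mathbf L^2$ satisfies, for some $\epsilon>0$,
\[
\int_{\abs x>r}\abs{q(x)}^2dx=O\left((\log r)^{-1-\epsilon}\right).
\]
\item[(ii)] \textup{(Boolean media.)} The medium takes one value on a union of balls and another value elsewhere. The centers form a homogeneous Poisson process, and the radii are independent copies of $R$, with $\EE R^s<\infty$ for some $s>2d-1$.
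\item[(iii)] \textup{(Finitary media.)} The medium is a finitary factor whose coding radius has a finite moment of some order $\kappa>d-1$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), define $g^r$ and $\omega^r$ by setting $q$ to zero outside the ball of radius $r/2$. Each $g(x)-g^r(x)$ is a centered Gaussian vector with mean square at most $\rho=C(\log r)^{-1-\epsilon}$. By Jensen's inequality, the integral $\Delta$ of $\abs{g-g^r}$ over the unit cube satisfies $\EE\exp(\Delta^2/4\rho)\le\sqrt2$. So Definition \ref{def:approx} holds with $\kappa=d$ and $\delta(r)=C(\log r)^{-\epsilon/2}$.

In (ii), discard the balls of radius greater than $r/2$. This affects the unit cube with probability at most $C\,\EE[R^d;\,R>r/2]\le Cr^{d-s}$. In (iii), replace the medium by $(I,1)$ on every unit cube whose coding radius exceeds $r$. In both cases $\delta=0$.
\end{proof}

\section{A medium with prescribed mobility}\label{sec:example}

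From now on $e$ is the first coordinate vector and $m=1$. We first build a network of segments, ordered by level, in which each segment ends where a segment of the next level begins. We then build a height function $U$ with ridges along the network. Finally we choose $a$ so that a force in the direction $e$ pushes the particle uphill. The parameters of level $k\ge1$ are
\[
Q_k=[2^k,2^{k+1}]\times[-2^k/k,\,2^k/k]^{d-1},\qquad L_k=k^{3d}2^k,\qquad h_k=10k^3 .
\]
Note that $h_k-h_{k-1}\ge10k^2$.

\subsection{The network}

In this subsection constants depend only on $d$.

Let $\Pi$ be a Poisson process of unit intensity on $\rr^d\times(0,\infty)$, regarded as a set of points of $\rr^d$ carrying labels. For a closed box $Q$, let $N(\Pi,Q)$ be the set of points that have the smallest label in some translate of $Q$. This set meets every translate of $Q$.

If $y\in N(\Pi,Q)$, then one of the $2^d$ translates of $Q/2$ with a corner at $y$ contains no smaller label. Hence the intensity of $N(\Pi,Q)$ is at most
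\begin{equation}\label{netintensity}
\int_0^\infty2^d\exp\left(-t\abs Q/2^d\right)dt=4^d/\abs Q .
\end{equation}

Take independent copies $\Pi_0,\Pi_1,\Pi'_1,\Pi_2,\Pi'_2,\ldots$ of $\Pi$. Let $\pi_k(y)$ be the point of $\Pi_k$ with the smallest label in $y+Q_k$. Let $\Gamma_k$ be the union of the boundaries of the cubes $y+[-2L_k,2L_k]^d$, over $y\in N(\Pi'_k,[-L_k,L_k]^d)$. Then
\begin{equation}\label{walls}
\text{every curve that starts at $x$ and leaves $x+[-3L_k,3L_k]^d$ meets $\Gamma_k$.}
\end{equation}
Also, $\PP(\dist(x,\Gamma_k)\le d)\le C/L_k$ for each $x$, by \eqref{netintensity}.

We define the sets of \textit{sources} $R_k$ recursively, starting from $R_1=N(\Pi_0,[0,1]^d)$. The network of level $k$ is the union of segments
\[
S_k=\bigcup_{y\in R_k}[y,\pi_k(y)].
\]
The set $R_{k+1}$ consists of
\begin{enumerate}
\item[(a)] all points of $N(\Pi_k,Q_k)$, and
\item[(b)] for each $y\in R_k$, all points of $y+\zz^d$ that lie within distance $k^3+d$ of $[y,\pi_k(y)]$ and within distance $d$ of $\Gamma_k$.
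\end{enumerate}
By (a), every segment of level $k$ ends in $S_{k+1}$. By (b),
\begin{equation}\label{promotion}
x\in\Gamma_k\ \text{ and }\ \dist(x,S_k)\le k^3\quad\Longrightarrow\quad\dist(x,S_{k+1})\le d .
\end{equation}
This will prevent the particle from moving forever between segments of one level.

Each $R_k$ is stationary; let $n_k$ be its intensity. A source of level $k$ has at most $C2^kk^{3(d-1)}$ candidate points in (b), and $\Gamma_k$ is independent of $(R_k,\Pi_k)$. Thus
\[
n_{k+1}\le Ck^{d-1}2^{-dk}+Ck^{-3}n_k ,
\]
which implies $n_k\le Ck^{d-1}2^{-dk}$. In particular $R_k$ is locally finite and $S_k$ is closed. For $\rho\le2^k$, the $\rho$-neighborhood of a segment of level $k$ has volume at most $C2^k\rho^{d-1}$. By stationarity,
\begin{equation}\label{sparse}
\PP\left(\dist(0,S_k)\le\rho\right)\le C\left(k\rho\,2^{-k}\right)^{d-1},
\end{equation}
and this bound is trivial for larger $\rho$. By the Borel--Cantelli lemma, $\dist(0,S_k)>2^{k/2}$ for all large $k$. We work on this event of full probability.

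\subsection{The height function and the coefficients}

Let $\eta$ be a smooth probability density with compact support in the open unit ball, and define
\[
V(x)=\max_{k\ge1}\left(h_k-\dist(x,S_k)\right),\qquad U=\log\left(\eta*\exp V\right).
\]
Locally only finitely many levels matter in the maximum. The function $V$ is $1$-Lipschitz and $V\ge-d$. Therefore $\abs{U-V}\le1$ and $\abs{\nabla U}\le1$, and each higher derivative of $U$ has a deterministic bound. Since $\dist(0,S_k)>2^{k/2}$ eventually, we also have
\begin{equation}\label{growth}
U(x)=O\left(\log^3\abs x\right),\qquad\abs x\to\infty .
\end{equation}
Define the open sets
\[
\Omega_k=\left\{U>h_k-5k^2\right\},\qquad W_k=\Omega_k\cap\left\{U<h_{k+1}-2(k+1)^2\right\}.
\]

\begin{lemma}\label{lem:geometry}
Let $k\ge2$.
\begin{enumerate}
\item[(i)] On $\Omega_k$ one has $\partial_1U\ge-\sqrt d/k$.
\item[(ii)] If $x\in W_k$ and $\dist(x,S_k)>k^2$, then $\nabla^2U(x)+2k^{-2}I$ is positive semidefinite, and its trace is at least $1-\abs{\nabla U(x)}^2$.
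\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\Omega_k$ and $\abs{y-x}<1$. Then $V(y)>h_k-5k^2-2>h_{k-1}$. Hence $V(y)=h_j-\abs{y-w}$ for some $j\ge k$ and some $w\in S_j$. We call such a pair $(j,w)$ \textit{active} at $y$.

The point $w$ is not the terminal point of a segment of level $j$. Otherwise it would lie in $S_{j+1}$ and produce a larger value. Let $u$ be the unit direction of a segment of level $j$ containing $w$. Then $w+tu\in S_j$ for small $t>0$, so $V(y+tu)\ge V(y)$. Wherever $V$ is differentiable, this gives $u\cdot\nabla V\ge0$. The component of $u$ orthogonal to $e$ has length at most $u_1\sqrt d/j$, and so $\partial_1V(y)\ge-\sqrt d/k$. Now $\nabla U(x)$ is the mean of $\nabla V$ under the probability measure
\[
\nu_x(dy)=\eta(x-y)\exp\left(V(y)-U(x)\right)dy .
\]
This proves (i).

In the situation of (ii), every active pair has $\abs{y-w}\ge k^2-1$. For $j=k$ this follows from the hypothesis on $x$. For $j>k$ it follows from $\abs{y-w}=h_j-V(y)\ge2(k+1)^2-2$. Thus, on the unit ball around $x$, the function $\exp V$ is a supremum of functions $f(y)=\exp(h_j-\abs{y-w})$ that are uniformly $C^2$ there. So it is semiconvex.

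At a point where $f$ is active, with $n=(w-y)/\abs{w-y}$,
\[
\nabla f=fn,\qquad\nabla^2f=f\left(n\otimes n-\frac{I-n\otimes n}{\abs{y-w}}\right)\ge f\left(n\otimes n-2k^{-2}I\right).
\]
There $f$ touches $\exp V$ from below. By Alexandrov's theorem, at almost every $y$ we therefore have $\abs{\nabla V}=1$ and
\[
\nabla^2\exp V\ge\left(\nabla V\otimes\nabla V-2k^{-2}I\right)\exp V .
\]
The singular part of the Hessian of a semiconvex function is nonnegative, so this inequality holds in the sense of distributions. Convolving with $\eta$ gives
\[
\nabla^2U(x)+2k^{-2}I\ge\int\nabla V\otimes\nabla V\,d\nu_x-\nabla U(x)\otimes\nabla U(x).
\]
The right side is a covariance matrix with trace $1-\abs{\nabla U(x)}^2$.
\end{proof}

Put $\varepsilon=1/10$. For $\abs p\le1$ define the symmetric matrix
\[
A(p)=(1-\varepsilon p_1)I+\varepsilon(e\otimes p+p\otimes e)+\frac{\varepsilon^2\abs p^2}{1-\varepsilon p_1}\,e\otimes e .
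\]
Direct multiplication gives
\begin{equation}\label{identities}
A(p)p=p+\frac{\varepsilon\abs p^2}{1-\varepsilon p_1}\,e,\qquad A(p)e=e+\varepsilon A(p)p .
\end{equation}
Let $K(p)$ be the symmetric part of the Jacobian of $p\mapsto A(p)p$. Both $A(p)$ and $K(p)$ are within $1/3$ of $I$ in operator norm, so their eigenvalues lie in $[1/2,3/2]$.

Let $\chi:\rr\to[0,1]$ be smooth, equal to zero on $(-\infty,0]$ and to one on $[1,\infty)$. For a constant $H$, to be chosen later, our medium is
\begin{equation}\label{themedium}
a=\left(1-\chi(U-H)\right)I+\chi(U-H)\,\mu A(\nabla U).
\end{equation}
It is uniformly elliptic, and its derivatives have deterministic bounds.

Fix $\lambda>0$, put $\theta=\varepsilon\lambda$, and abbreviate $A=A(\nabla U)$. By \eqref{identities}, on $\{U>H+1\}$ the generator is
\begin{equation}\label{channelgen}
\gen=\mu\left[\tfrac12\dv(A\nabla)+\theta A\nabla U\cdot\nabla+\lambda\partial_1\right].
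\end{equation}
The first two terms describe a reversible diffusion that is attracted to large values of $U$. The last term is a translation at speed $\mu\lambda$.

\subsection{Capture of the particle}

Constants may now depend on $d,\mu,H$, and $\lambda$. They do not depend on $k$, on the starting point, or on the realization of the medium.

\begin{lemma}\label{lem:level}
Let $\sigma_k$ be the exit time of $X$ from $W_k$. For all $k\ge C$ and all $x$ with $U(x)\ge h_k-2k^2$,
\[
P_x\left(\sigma_k<\infty,\ U(X(\sigma_k))\ge h_{k+1}-2(k+1)^2\right)\ge1-CL_k\exp(-3\theta k^2).
\]
\end{lemma}

\begin{proof}
Take $k$ so large that \eqref{channelgen} holds on $\Omega_k$. Let $W'_k=W_k\cap\{\dist(\cdot,S_k)>k^2\}$ and $p=\nabla U$. On $W'_k$, Lemma \ref{lem:geometry}(ii) gives
\[
\dv(Ap)=\tr\left(K(p)\nabla^2U\right)\ge\tfrac12\left(1-\abs p^2\right)-3dk^{-2}.
\]
Combining this with Lemma \ref{lem:geometry}(i), we get, for large $k$,
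\[
\gen U-\frac{\mu\theta}2\,p\cdot Ap\ge\mu\left[\frac{1-\abs p^2}4+\frac{\theta\abs p^2}4-\frac Ck\right]\ge c>0 .
\]
The left side equals $-\theta^{-1}\exp(\theta U)\,\gen\exp(-\theta U)$. Therefore
\begin{equation}\label{lyapunov}
\gen U\ge c\quad\text{and}\quad\gen\exp(-\theta U)\le0\qquad\text{on }W'_k .
\end{equation}

We claim that
\begin{equation}\label{exittime}
\sup_yE_y\sigma_k\le CL_k .
\end{equation}
By Lemma \ref{lem:ballistic} and \eqref{walls}, from any starting point the particle hits $\Gamma_k$ by time $CL_k$ with probability at least $3/4$. Suppose it does so at a point $y$, before leaving $W_k$. Then $\dist(y,S_k)>k^3$. Otherwise \eqref{promotion} would give $U(y)\ge h_{k+1}-d-1$, which is impossible in $W_k$ for large $k$.

Restart at $y$, and let $\sigma'$ be the first time that the particle leaves $W_k$ or reaches distance $k^3/2$ from $y$. Until then it stays in $W'_k$. The oscillation of $U$ on $W_k$ is at most $Ck^2$, so \eqref{lyapunov} and Dynkin's formula give $E_y\sigma'\le Ck^2$. The coefficients of $\gen$ are bounded, hence also $E_y\abs{X(\sigma')-y}\le Ck^2$. By Markov's inequality, $\sigma_k=\sigma'\le L_k$ with probability at least $1-C/k$.

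Altogether, from any starting point, $\sigma_k\le CL_k$ with probability at least $1/2$. Iterating with the Markov property proves \eqref{exittime}.

On $W_k\setminus W'_k$ we have $U\ge h_k-k^2-1$. Since the derivatives of $U$ are bounded, this and \eqref{lyapunov} show that $\gen\exp(-\theta U)\le C\exp(-\theta(h_k-k^2))$ on all of $W_k$. By Dynkin's formula and \eqref{exittime},
\[
E_x\exp\left(-\theta U(X(\sigma_k))\right)\le CL_k\exp\left(-\theta(h_k-2k^2)\right).
\]
So the exit takes place at height $h_k-5k^2$ with probability at most $CL_k\exp(-3\theta k^2)$. In the remaining case the height is at least $h_{k+1}-2(k+1)^2$.
\end{proof}

\begin{lemma}\label{lem:capture}
For every $x$, we have $U(X(t))\to\infty$ almost surely under $P_x$.
\end{lemma}

\begin{proof}
The error terms in Lemma \ref{lem:level} are summable. Choose $k_0\ge2$ so that the lemma applies for $k\ge k_0$ and their sum over these $k$ is at most $1/2$. Start from a point where $U\ge h_{k_0}-2k_0^2$, and apply the lemma at the levels $k_0,k_0+1,\ldots$ in turn. With probability at least $1/2$ every stage succeeds. During stage $k$ the particle stays in $\Omega_k$, and by continuity the stages cannot accumulate in finite time. So on this event $U(X(t))\to\infty$.

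The set $R_{k_0}$ meets every translate of $Q_{k_0-1}$, and $U\ge h_{k_0}-2$ within unit distance of $R_{k_0}$. By the lower bound in Theorem \ref{thm:classical}(i), the particle reaches this region from any point with probability at least $c$. Hence the shift invariant event $\{U(X(t))\to\infty\}$ has probability at least $c/2$ from every starting point. By L\'evy's zero-one law it has probability one.
\end{proof}

We can now complete the analysis of the example.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Take the medium \eqref{themedium}. Property (i) is clear from the construction. As $H\to\infty$ the ellipticity constant stays fixed, while $\PP(a(0)\ne I)\le\PP(U(0)>H)\to0$. By \eqref{voigt}, property (iii) holds for $H$ large.

For (ii), repeat the construction with the maximum defining $V$ restricted to the levels $j\le k$. This maximum is still at least $-d$, so level $j$ matters only within distance $h_j+d$ of $S_j$. The recursive step at level $j$ looks no further than $CL_j$. Hence the truncated medium depends on the Poisson processes only within distance $CL_k$. It agrees with $a$ on the unit cube unless $\dist(0,S_j)\le h_j+3d$ for some $j>k$. By \eqref{sparse} this has probability at most $C(k^42^{-k})^{d-1}$. Choosing the largest $k$ with $CL_k\le r$ gives (ii); bounded values of $r$ are absorbed in the constant. If $\xi_z$ denotes the Poisson processes over $z+[0,1)^d$, shifted to the origin, the truncated media are the factors required in Definition \ref{def:approx}.

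It remains to prove (iv). We use the exponential weights of Davies \cite{D}. Fix $b\in\rr^d\setminus\{0\}$ and put $w(x)=\exp(2\theta U(x)-2b\cdot x)$. Let $k$ be large and $f\in C_c^\infty(\Omega_k)$. By \eqref{channelgen}, integration by parts, and Lemma \ref{lem:geometry}(i),
\[
\begin{split}
\int f\,\gen f\,w\,dx&=\mu\int\left[-\tfrac12\nabla f\cdot A\nabla f+f\,b\cdot A\nabla f+\lambda(b_1-\theta\partial_1U)f^2\right]w\,dx\\
&\le\left(\mu\abs b^2+\mu\lambda b_1+C/k\right)\int f^2w\,dx .
\end{split}
\]
Let $T_t$ be the semigroup of $X$ killed on leaving $\Omega_k$. It follows that
\begin{equation}\label{davies}
\norm{T_tf}_{\mathbf L^2(w)}\le\exp\left\{t\left(\mu\abs b^2+\mu\lambda b_1+C/k\right)\right\}\norm f_{\mathbf L^2(w)} .
\end{equation}
Indeed, on the intersection of $\Omega_k$ with a ball this is the usual energy estimate for the Dirichlet problem, and one exhausts $\Omega_k$ by monotone convergence.

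Fix $k$ with $C/k<\mu\abs b^2/2$. Let $f_n$ be the indicator of the set
\[
\left\{x\in\Omega_k:\ \abs x\le n^2,\ \ b\cdot x\ge n\left(\mu\lambda b_1+2\mu\abs b^2\right)\right\}.
\]
By \eqref{growth} and \eqref{davies},
\[
\norm{T_nf_n}_{\mathbf L^2(w)}\le\exp\left\{-n\mu\abs b^2/2+O(\log^3n)\right\}.
\]
Hence $\sum_nT_nf_n(x)<\infty$ for almost every $x\in\Omega_k$. The coefficients are bounded, so $\abs{X(n)}\le n^2$ eventually. By the Borel--Cantelli lemma, for almost every starting point,
\begin{equation}\label{onesided}
\limsup_{n\to\infty}\frac{b\cdot X(n)}n\le\mu\lambda b_1+2\mu\abs b^2
\end{equation}
almost surely on the event that $X$ never leaves $\Omega_k$.

By Lemma \ref{lem:capture}, the particle started at the origin stays in $\Omega_k$ from some positive integer time on. At each positive integer time its law has a density. By the Markov property, \eqref{onesided} therefore holds almost surely.

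Apply this with $b$ equal to $\pm1/j$ times a coordinate vector, and let $j\to\infty$. We obtain $X(n)/n\to\mu\lambda e$. By Theorem \ref{thm:classical}(i), the displacement during $[n,n+1]$ is almost surely $o(n)$. This proves (iv).
\end{proof}

\end{document}
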